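\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{\mathrm{loc}}

\title{Chains of folds and wandering Fatou components for cubic H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are H\'enon maps of degree three, with real coefficients, that have a wandering Fatou component in $\C^2$. The known examples, due to Berger and Biebler, have degree at least five, and these authors asked whether a lower degree is possible. Their construction uses five parameters, while ours uses three. It has the following parts: (i) a normal form for the folds created near homoclinic tangencies, (ii) transition maps along a horseshoe that link one fold to the next, (iii) production of new folds by passing again, off center, through earlier ones, which amplifies their dependence on the parameters, (iv) selection of a parameter in a nested sequence of windows. We then verify the hypotheses of the construction near the cubic Chebyshev polynomial.
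\end{abstract}

\maketitle

\section{Introduction}

Let $f(x,y)=(P(x)-by,x)$ be a H\'enon map of $\C^2$, where $P$ is a polynomial of degree at least two and $b\neq0$. Apart from the set of escaping points, its Fatou components are the components of the interior of the set $K^+$ of points with bounded forward orbit. A component is wandering if it is not periodic. Polynomials in one variable have no wandering components \cite{Su}. The corresponding problem for H\'enon maps goes back to \cite{BS1,BS2}. Non-invertible polynomial examples in $\C^2$ were found in \cite{ABDPR}, and invertible ones by Berger and Biebler \cite{BB}; see also the survey \cite{Be}. The maps in \cite{BB} have degree six. That paper observes that its method also applies in degree five, and asks whether there is an example of degree at most four \cite[Question 0.9]{BB}. We answer this question in degree three.

\begin{theorem}\label{thm:main}
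There are $(\alpha,\gamma,b)\in\R^3$ arbitrarily close to $0$, with $b\ne0$, such that
\begin{equation}\label{eq:henon}
f(x,y)=(x^3-3x+\alpha x+\gamma-by,\;x)
\end{equation}
has a wandering Fatou component. This component meets $\R^2$, and contains an open set of points whose orbits accumulate on a real horseshoe.
\end{theorem}

The first ingredient of the proof is the fold, an iterate of $f$ that looks like $(x,y)\mapsto(t+(x^2+y)/w,\,0)$ in suitable charts. It sends a box of horizontal size $\rho$ to one of size about $\rho^2/|w|$, displaced by the offset $t$. An infinite chain of folds with small enough offsets therefore carries an open set along forever. This scenario is due to Colli and Vargas \cite{CV}, and was developed in \cite{KS,BB}. From \cite{BB} we also take the plan of adjusting the offsets one after another inside a fixed finite-dimensional family, with new tangencies supplied by Newhouse's gap lemma. Background is collected in Section~\ref{sec:prelim}, and folds are defined in Section~\ref{sec:fold}.

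The second ingredient is the transition map, which follows an orbit of a horseshoe and brings the image of one fold to the critical point of the next. It is discussed in Section~\ref{sec:transition}. Each new link requires a change of parameter, and this change must not spoil the earlier links. In \cite{BB} this requirement is what calls for five parameters. The bookkeeping that we use for three parameters is set up in Section~\ref{sec:chain}.

The third ingredient, and the new one, is the replay map of Section~\ref{sec:replay}. We start from an unstable leaf next to an earlier critical point and run through the most recent links a second time, at a controlled distance from their critical points. The result is a new fold whose offset is very sensitive to the offset of the last completed link. It can thus be adjusted by a change of parameter that the completed links tolerate. Passing near a fold without meeting its critical point is akin to the parabolic composition of Palis and Yoccoz \cite{PY}. Here the purpose is to gain speed with respect to the parameter.

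In Section~\ref{sec:theorem} we combine these ingredients for any strongly dissipative three-parameter family with a thick horseshoe and three independent tangencies. The Appendix treats the family \eqref{eq:henon}. We do not obtain the local density of parameters or the statistical properties proved in \cite{BB}, and we do not settle the quadratic case, which has only two parameters.

One round of the construction runs as follows:
\begin{itemize}
\item Replay the last links of the chain along a Cantor set of unstable leaves.
\item Complete the next link, in such a way that the critical values of the replay are interleaved with the stable leaves of the horseshoe.
\item Select by the gap lemma a leaf whose critical value lies on a stable leaf. This gives a new fold.
\item Take the three most recent offsets as coordinates on a smaller parameter window.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

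This section fixes the hypotheses and the coordinates near the horseshoe, and states the known results that we use.

We write $\D(r)=\{|x|<r\}\subset\C$. A holomorphic map is \emph{real} if it commutes with complex conjugation. The notation $a\lesssim b$ means $a=O(b)$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\subsection{Horseshoes and adapted charts}
Let $f=f_\xi$ be a real holomorphic family of polynomial automorphisms of $\C^2$, defined for $\xi\in\C^3$ near a point $\xi^0\in\R^3$. A horseshoe is a transitive, locally maximal, hyperbolic Cantor set of saddle type. Put $A=10^6$. We assume the following at $\xi^0$.
\begin{itemize}
\item[(H1)] There is a horseshoe $\Lambda\subset\R^2$, containing a fixed point $p$, such that $|\det Df|\,M^A<1$, where $M=\max_\Lambda\|Df\|$.
\item[(H2)] There are horseshoes $\Lambda_1,\Lambda_2\subset\Lambda$, periodic points $p_l\in\Lambda_l$, and dynamically defined Cantor sets $K^s\subset\Lambda_1\cap W^s(p_1)$, $K^u\subset\Lambda_2\cap W^u(p_2)$ whose thicknesses satisfy $\tau(K^s)\tau(K^u)>1$.
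\item[(H3)] The point $p$ has three real quadratic homoclinic tangencies whose splitting functions are local coordinates at $\xi^0$.
\end{itemize}

A point of $\Lambda$ and its holomorphic continuation are denoted by the same letter. Fix a small complex neighborhood $\mathcal U$ of $\xi^0$. The local stable and unstable manifolds of $z\in\Lambda$ are holomorphic graphs of uniform size that depend holomorphically on $\xi\in\mathcal U$. Straightening both gives real charts $\psi_z(x,y)$ centered at $z$, holomorphic in $(x,y,\xi)$, in which
\[W^u_\loc(z)=\{y=0\},\qquad W^s_\loc(z)=\{x=0\}.\]
These charts are defined on a fixed bidisc, and they and their inverses have uniformly bounded derivatives. If $k\in\Lambda\cap W^u_\loc(z)$ is near $z$ and has coordinates $(u_k(\xi),0)$ in $\psi_z$, then
\begin{equation}\label{eq:change}
\psi_k^{-1}\psi_z(x,y)=\big((x-u_k)\,g(x,\xi)+O(|y|),\ O(|y|)\big),\qquad |g|\asymp1.
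\end{equation}

We often use Harnack's inequality in the following form. If $h$ is holomorphic, bounded and nowhere zero on a fixed domain, then on a fixed smaller domain
\begin{equation}\label{eq:harnack}
|\nabla\log h|\lesssim1+\big|\log|h|\big|.
\end{equation}

\begin{lemma}\label{lem:passage}
There is $\delta>0$ such that, for $z\in\Lambda$, $n\ge1$ and $\xi\in\mathcal U$,
\[\psi_{f^nz}^{-1}f^n\psi_z(x,y)=(\sigma x\exp\chi,\ \lambda y\exp\chi')\qquad\text{for }|\sigma x|<\delta,\ |y|<\delta .\]
Here $\sigma,\lambda$ depend only on $(z,n,\xi)$, the functions $\chi,\chi'$ are holomorphic and bounded by $1/100$, and $|\lambda|\lesssim|\sigma|^{-A}$.
\end{lemma}

\begin{proof}
The axes are invariant. So one iterate multiplies each coordinate by the corresponding derivative at the origin, times $1+O(|x|+|y|)$. By hyperbolicity and induction on $k$, the orbit satisfies $|x_k|\lesssim\delta\mu^{k-n}$ and $|y_k|\lesssim\delta\mu^{-k}$ for some $\mu>1$. Hence $\chi,\chi'=O(\delta)$. The last claim follows from $|\sigma\lambda|\asymp|\det Df|^n$ and (H1), which persists on $\mathcal U$.
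\end{proof}

\subsection{Thickness}
The thickness $\tau(K)$ of a Cantor set $K\subset\R$ is the infimum of $\operatorname{dist}(I,J)/\min(|I|,|J|)$ over pairs of distinct components $I,J$ of $\R\setminus K$ (gaps), not both unbounded. We use these standard facts \cite[Chapter 4 and Appendix 1]{PT}.
\begin{itemize}
\item (Gap lemma.) If $\tau(K)\tau(K')>1$ and neither set lies in a gap of the other, then $K\cap K'\ne\emptyset$.
\item If $\tau(K)\ge1$, then $K$ has Hausdorff dimension at least $\log2/\log3$.
\item The thickness of a dynamically defined Cantor set depends continuously on the parameter.
\item For real parameters, the stable and unstable laminations of $\Lambda$ extend to $C^1$ foliations with H\"older derivatives, with uniform bounds.
\end{itemize}

\begin{lemma}\label{lem:copies}
After shrinking $\mathcal U$, there are $\tau^u>1$ and $\tau^s>1/\tau^u$ with the following property. Given $z\in\Lambda$, a real $\xi'\in\mathcal U$ and a small $r>0$, there is a Cantor set in $\Lambda\cap W^u_\loc(z)$ which at $\xi'$ has diameter $\asymp r$ and lies within distance $r$ of $z$, and which has thickness larger than $\tau^u$ at every real parameter in $\mathcal U$. The same holds with $s$ in place of $u$.
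\end{lemma}

\begin{proof}
The entropy of $\Lambda$ is at most $\log M$, and $f^n$ contracts stable arcs by $O(M^{-An})$. Thus $K^s$ has dimension at most $1/A$. It follows that $\tau(K^s)<1$, and so $\tau(K^u)>1$. Take $\tau^u,\tau^s$ slightly smaller than these thicknesses.

Cut $K^u$ along all gaps longer than a small number, and keep one of the pieces. For nearby parameters the gaps inside this piece remain shorter than the two gaps bounding it. So the piece is at least as thick as the continuation of $K^u$.

By transitivity and the local product structure, a bounded number of backward iterates and a stable holonomy carry the piece into $W^u_\loc(f^{-n}z)$, for any $z$ and $n$. Apply $f^n$ or $f^{-n}$ according to the following rule: for the unstable set we carry the piece into $W^u_\loc(f^{n}z)$ and apply $f^{-n}$, while for the stable set we exchange the two directions of time. Choose $n$ so that the image has the required size at $\xi'$. The distortion of the whole transport is as close to $1$ as we wish, uniformly in $z,n,\xi$, provided that the piece is small enough.
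\end{proof}

\subsection{Tangencies and periodic Fatou components}
The next two theorems are needed only in the Appendix.

\begin{theorem}[Newhouse \cite{Ne}; see \cite{Ro} and {\cite[Chapter 6]{PT}}]\label{thm:newhouse}
Suppose that a smooth one-parameter family of surface diffeomorphisms generically unfolds a quadratic homoclinic tangency of an area-contracting saddle $p$. Then there are arbitrarily close parameters at which $p$ belongs to a horseshoe satisfying {\rm(H2)} and again has a quadratic homoclinic tangency that unfolds generically in the family.
\end{theorem}

\begin{theorem}[\cite{BS2,LP}]\label{thm:LP}
Let $F$ be a composition of H\'enon maps, of degree $d$, with $|\det DF|<d^{-2}$. An invariant Fatou component $\Omega\subset K^+$ is the basin of an attracting fixed point, of a rotation disc or annulus contained in $\Omega$, or of a semi-parabolic fixed point. In particular, the $\omega$-limit set of a point of $\Omega$ is either contained in $\Omega$ or is a semi-parabolic fixed point.
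\end{theorem}

\section{Folds}\label{sec:fold}

We now introduce charts centered at critical points, and the normal form of the maps between them. Let $W\subset\mathcal U$ be a domain invariant under conjugation, and put $R=\delta/100$.

\begin{definition}
A \emph{frame} over $W$, based at $\zeta\in\Lambda$, is a chart
\[\phi(x,y)=\psi_\zeta\big(c(\xi)+x,\ y/\kappa\big),\]
where $c$ is real holomorphic on $W$, $|c|<R$, and $\kappa\ne0$ is a real constant.
\end{definition}

\begin{definition}
A \emph{fold} over $W$ is a positive iterate of $f_\xi$, read from a frame to a frame or to a chart $\psi_z$, which is defined for $\xi\in W$, $|x|^2<R'|w|$, $|y|<R'|w|$, and has there the form $(X,Y)$ with
\[X=t(\xi)+\frac{x^2U+yV+E}{w},\qquad |U-1|\le\tfrac12,\quad|V-1|\le\tfrac12 .\]
Here $w\neq0$ is a real constant, and $t(\xi)$ and $U,V,E,Y$ (functions of $x,y,\xi$) are real holomorphic. We call $t$ the \emph{offset}, $|w|$ the \emph{width}, $R'$ the \emph{radius}, $\sup|E|$ the \emph{error}, and $\sup|Y|$ the \emph{height}.
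\end{definition}

If the target is $\psi_z$, the offset measures the distance from the critical value to $W^s_\loc(z)$. If the target is a frame, it measures the distance to the center of that frame.

\section{Transition maps}\label{sec:transition}

A transition map magnifies a small horizontal interval to size of order one, and flattens the vertical direction. In this section $\theta$ is small, $o(1)$ refers to $\theta\to0$, and $W$ contains a real point and has diameter at most $\theta$.

\begin{definition}
Let $z,\zeta\in\Lambda$, and let $z_1=\psi_z(u(\xi),0)$ be a point of $\Lambda$. A \emph{transition map} from $\psi_z$ to $\psi_\zeta$, with base $z_1$ and expansion $S>0$, is an iterate of the form
\[\psi_\zeta^{-1}f^n\psi_z(X,Y)=\big(T(X,\xi)+O(S|Y|),\ O(\theta^A)\big)\]
for $S|X-u|<\delta/3$, $|Y|<\theta^2$, $\xi\in W$, where
\[T=\pm S(X-u)\exp\chi\big(S(X-u),\xi\big),\qquad|\chi|\le1/40,\]
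and the oscillation of $\chi$ in its second argument is $o(1)$.
\end{definition}

By Cauchy's estimate,
\begin{equation}\label{eq:Tder}
|\pm S^{-1}\partial_XT-1|\le1/10\qquad\text{for }S|X-u|<\delta/6 .
\end{equation}

\begin{proposition}\label{prop:transition}
Let $z\in\Lambda$, and let $r\le\theta$ satisfy $\log(1/r)\lesssim\log(1/\theta)$.
\begin{itemize}
\item[(i)] There is a transition map from $\psi_z$ to some chart, with base $z$ and $S\asymp1/r$.
\item[(ii)] Let $\zeta\in\Lambda$, and let $k\in\Lambda\cap W^u_\loc(z)$ be at distance $o(1)$ from $z$. There is a transition map from $\psi_z$ to $\psi_\zeta$, with base within $O(r)$ of $k$ and $S\asymp1/(r\theta)$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:harnack}, each multiplier $\sigma$ below is constant on $W$ up to a factor $1+o(1)$. For (i), use Lemma~\ref{lem:passage} with $|\sigma|\asymp1/r$.

For (ii), choose $n_1,n_2$ so that $f^{n_1}$ expands by $\asymp1/r$ at $k$, and $f^{n_2}$ expands by $\asymp1/\theta$ at $f^{-n_2}\zeta$. By transitivity and the local product structure, there is $z'\in\Lambda$ on a short unstable arc through $f^{n_1}k$ such that $f^{n_0}z'$ lies on a short stable arc through $f^{-n_2}\zeta$, with $n_0$ bounded. Let $z_1=f^{-n_1}z'$.

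Change to the chart $\psi_{z_1}$ by \eqref{eq:change}, apply Lemma~\ref{lem:passage} for $n_1+n_0$ iterates, and change to the chart of $f^{-n_2}\zeta$. This last change preserves the stable axis. In the range under consideration the horizontal coordinate is so far $O(\theta)$, so the horizontal distortion is $1+o(1)$. A second application of Lemma~\ref{lem:passage}, for $n_2$ iterates, gives the form of $T$ and the vertical bound $O(\theta^A)$.
\end{proof}

\begin{lemma}\label{lem:compose}
Consider a fold with target $\psi_z$, offset $t$, width $|w|$, radius at least $R/S$, error $o(|w|/S)$ and height $\eta<\theta^2$. Compose it with a transition map of expansion $S$, over parameters for which $S|t-u|<\delta/10$. The result is a fold with offset $T(t,\xi)$, width $|w|/S$, radius $R$ and height $O(\theta^A)$, provided that $|U-1|,|V-1|\le1/3$ at the start. The functions $U,V,E$ are multiplied by a factor within $1/10$ of $1$, and $O(|w|\eta)$ is added to $E$.
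\end{lemma}

\begin{proof}
On the new domain, $S|X-t|\le3R+o(1)$. So \eqref{eq:Tder} applies to the difference quotient $(T(X)-T(t))/(X-t)$, which gives the factor. The term $O(S|Y|)$ gives the addition to $E$.
\end{proof}

The same argument applies to the change of chart \eqref{eq:change} on a region of size $o(1)$. In that case the width changes by a bounded factor, and the factor multiplying $U,V,E$ is $1+o(1)$.

\section{Chains of folds}\label{sec:chain}

This section describes the object on which the induction is carried out.

\subsection{Scales}
Put $\eps=10^{-4}$ and
\[a_0=10,\quad a_1=19,\quad a_2=37,\quad a_3=55,\quad a_m=76\,(6/5)^{m-4}\ \ (m\ge4).\]
For a large number $L$ let
\[\rho_m=e^{-La_m},\qquad\theta_m=\rho_m^{\eps},\qquad\omega_m=\rho_{m-1}^2/\rho_m .\]
The $m$-th box will have size $\rho_m$, and the fold leading to it will have width $\asymp\omega_m$. From now on implied constants are independent of $L$ and of all indices, and $o(1)$ tends to zero as $L\to\infty$, uniformly in the indices. We have
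\begin{equation}\label{eq:ratios}
6/5\le a_{m+1}/a_m<2,\qquad\rho_m\le\omega_m\le\rho_m^{1/37},\qquad\theta_m^A=\rho_m^{100}.
\end{equation}

\begin{lemma}\label{lem:numbers}
Let $\mu_j=\frac74a_{j+2}-\frac12a_{j+1}-a_{j+3}$. Then $\mu_0>20\eps a_1$. For $j\ge1$ and $i=\max(0,j-15)$,
\[\mu_j>2a_i-2^{i-j}a_{j+1}+16\eps a_{j+1},\qquad a_j\le30\,a_{i+1}.\]
\end{lemma}

\begin{proof}
We have $\mu_0=1/4$. For $j=1,\dots,5$ the values of $\mu_j$ are
\[1.75,\quad14.3,\quad12.16,\quad14.592,\quad17.5104,\]
while those of $20-2^{-j}a_{j+1}$ are
\[1.5,\quad6.25,\quad10.5,\quad14.3,\quad16.58,\]
and $16\eps a_{j+1}<0.18$. For $j\ge6$, $\mu_j-16\eps a_{j+1}=0.1584\,a_{j+1}$. This exceeds $2a_0$ because $a_7>131$. For $j>15$ it exceeds $2a_i$ because $(6/5)^{16}>18$. Finally, the largest value of $a_j/a_{i+1}$ is $a_{15}/a_1=4(6/5)^{11}<30$.
\end{proof}

\subsection{Chains}
\begin{definition}\label{def:chain}
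A \emph{chain of length} $j\ge1$ consists of the following data.
\begin{itemize}
\item[(a)] A \emph{window} $W_j\subset\mathcal U$ of diameter at most $\theta_j^3$, with a real biholomorphism
\[(t_j,s,v):W_j\to\D(R)\times\D(R)\times\D(\theta_j^2).\]
The preimage of $0$ is the center $\xi_j$.
\item[(b)] Frames $\phi_0,\dots,\phi_{j+1}$ over $W_j$, with data $(\zeta_m,c_m,\kappa_m)$ such that $\theta_m\le|\kappa_m|\le\theta_m^{-1}$.
\item[(c)] The following folds over $W_j$:
\begin{itemize}
\item $F_m$ from $\phi_{m-1}$ to $\phi_m$, for $1\le m\le j$, with offset $t_m$, radius $R$ and width $\asymp\omega_m$;
\item $G$ from $\phi_j$ to a chart $\psi_z$, with offset $s$, radius $R$, width $\asymp\omega_{j+1}\theta_j^{-4}$, height at most $\rho_{j+1}^{20}$, and $|U-1|,|V-1|\le1/5$;
\item $H$ from $\phi_{j+1}$ to a chart $\psi_{z'}$, with offset $v$, radius $\theta_j^2$, $U,V=1+o(1)$, and width $w_H$ satisfying
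\begin{equation}\label{eq:wH}
\omega_{j+2}\,\rho_j^{-1/2}\rho_{j+1}^{-1/4}\theta_j^{-15}\le w_H\le1.
\end{equation}
\end{itemize}
The fold with source $\phi_{m-1}$ has height at most $\rho_m^5$ and error $O(\rho_m^5)$.
\item[(d)] On $W_j$ the offsets satisfy
\begin{align}
|t_{m-1}|&\le\theta_{m-1}^{-3}\omega_m^{1/2}|t_m|+2\theta_{m-1}\rho_{m-1}&&(2\le m<j),\label{eq:old}\\
|t_{j-1}|&\le\theta_{j-1}^{-3}\omega_j^{1/2}(|t_j|+|v|)+\theta_{j-1}\rho_{j-1}&&(\text{if }j\ge2).\label{eq:last}
\end{align}
\end{itemize}
\end{definition}

Each fold will be created in the role of $H$, with $U,V=1+o(1)$. One transition map turns it into $G$, and a second one into some $F_m$. The constants in the widths of $G$ and $F_m$ will be those of Proposition~\ref{prop:transition}. For these reasons the constants in the definition do not deteriorate as $j$ grows.

\section{Replay map}\label{sec:replay}

In this section we run through the last links of a chain away from their critical points, and obtain a Cantor set of candidates for the next fold. Fix a chain of length $j$, and put
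\[\theta=\theta_j,\quad i=\max(0,j-15),\quad d_m=\rho_m\big(\theta^{-3}\rho_{j+1}^{-1}\big)^{2^{m-j-1}}\ \ (0\le m\le j),\quad\beta=\theta^4d_j^{1/2}.\]
The number $d_m$ is the distance at which we pass the center of $\phi_m$. By the definitions and \eqref{eq:ratios},
\begin{equation}\label{eq:d}
d_j^2=\omega_{j+1}\theta^{-3},\qquad d_{m-1}^2=\omega_md_m,\qquad\rho_m\le d_m\le\theta_m^{100}.
\end{equation}
We use two subsets of $W_j$:
\begin{align*}
W'&=\{|t_j|<d_j,\ |s|<\theta^{1/2},\ |v|<\beta\},\\
W''&=\{|t_j|<\theta^{1/2}d_j,\ |s|<\theta^{1/2}/2,\ |v|<\beta/2\}.
\end{align*}

\subsection{A polynomial model}
\begin{lemma}\label{lem:offsets}
On $W'$ we have $|t_m|\le3\theta_md_m$ for $1\le m<j$.
\end{lemma}

\begin{proof}
By \eqref{eq:last} and \eqref{eq:d},
\[|t_{j-1}|\le\theta_{j-1}^{-3}(d_j^{1/2}+\theta^4)\,d_{j-1}+\theta_{j-1}\rho_{j-1}\le3\theta_{j-1}d_{j-1}.\]
If $m<j$ and $|t_m|\le d_m$, then \eqref{eq:old} gives
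\[|t_{m-1}|\le\theta_{m-1}^{-3}d_m^{1/2}d_{m-1}+2\theta_{m-1}\rho_{m-1}\le3\theta_{m-1}d_{m-1}.\qedhere\]
\end{proof}

The \emph{replay map} is $G\circ F_j\circ\dots\circ F_{i+1}$. It goes from $\phi_i$ to $\psi_z$. Write $x=d_i\hat x$, $y=d_i^2\hat y$ and $t_j=d_j\hat t$.

\begin{proposition}\label{prop:model}
For $(\hat x,\hat y)$ in any fixed bounded subset of $\C^2$ and $\xi\in W'$, the replay map is defined when $L$ is large. Its first coordinate is
\[X=s+\theta\big(Q(\hat x,\hat y,\hat t)+o(1)\big),\qquad Q=b_1\big(\hat t+b_2(\hat x^2+b_3\hat y)^N\big)^2,\]
where $N=2^{j-i-1}\le2^{14}$ and the $b_l$ are real constants with $|b_l|\asymp1$.
\end{proposition}

\begin{proof}
Consider $F_m$ at points with $|x|^2,|y|\lesssim d_{m-1}^2=\omega_md_m$. These points fill a part of relative size $o(1)$ of its domain, and $W'$ has relative size $o(1)$ in $W_j$. By Cauchy's estimate, $U$ and $V$ equal their real values at $(0,0,\xi_j)$ up to $o(1)$. The error of $F_m$ is $o(d_{m-1}^2)$ and its height is $o(d_m^2)$.

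Thus the first coordinate of $F_{i+1}$ is $t_{i+1}+d_{i+1}\big(\mathrm{const}\cdot(\hat x^2+b_3\hat y)+o(1)\big)$. Each later $F_m$ sends a point with first coordinate $d_{m-1}q$, $q=O(1)$, to one with first coordinate $t_m+d_m(\mathrm{const}\cdot q^2+o(1))$. In the same way $G$ sends $d_jq$ to $s+\theta(\mathrm{const}\cdot q^2+o(1))$. All these constants are real and have modulus $\asymp1$. By Lemma~\ref{lem:offsets}, $t_m=o(d_m)$ for $m<j$. As there are at most $16$ maps, the formula follows.
\end{proof}

\subsection{Critical values along nearby leaves}
\begin{proposition}\label{prop:leaves}
There are a Cantor set $\mathcal K\subset\Lambda\cap W^s_\loc(\zeta_i)$ and real holomorphic functions $Z_\zeta$ on $W''$, $\zeta\in\mathcal K$, with the following properties.
\begin{itemize}
\item[(i)] For a real constant $b_4$ with $|b_4|\asymp1$,
\[|Z_\zeta-s|\lesssim\theta,\quad\partial_sZ_\zeta=1+o(1),\quad|\partial_vZ_\zeta|\lesssim\theta/\beta,\quad\partial_{t_j}Z_\zeta=(b_4+o(1))\,\theta/d_j .\]
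\item[(ii)] For real $\xi\in W''$ the map $\zeta\mapsto Z_\zeta(\xi)$ is monotone. Its image $C(\xi)$ is a Cantor set of diameter $\asymp\theta^2$ and thickness at least $\tau^s(1-o(1))$.
\item[(iii)] For each $\zeta\in\mathcal K$ there is a frame $\phi$ over $W''$, based at $\zeta$, with $|\kappa|\asymp|\kappa_i|$, from which the replay map is a fold with offset $Z_\zeta$, width $\asymp d_i^2/\theta$, radius $\asymp\theta^{3/2}$, error zero, height at most $\rho_{j+1}^{20}$, and $U,V=1+o(1)$. The points $\zeta$ and $\phi(0)$ are within $O(d_i)$ of $\zeta_i$ and $\phi_i(0)$.
\end{itemize}
In {\rm(iii)} we assume $|c_i|<R/C$ for a large fixed constant $C$, so that $|c|<R$.
\end{proposition}

\begin{proof}
Let $r_0=d_i^2/|\kappa_i|$, which is $o(d_i)$. Apply Lemma~\ref{lem:copies} at $\xi_j$ twice. The first application gives a point of $\Lambda\cap W^s_\loc(\zeta_i)$ at distance $\asymp r_0$ from $\zeta_i$. The second, at that point, gives $\mathcal K$ with diameter $\asymp\theta r_0$.

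In the frame $\phi_i$, the leaves $W^u_\loc(\zeta)$, $\zeta\in\mathcal K$, are graphs $y=h_\zeta(x,\xi)$. They are disjoint from each other and from $\{y=0\}$, also for complex $x$ and $\xi$. Apply \eqref{eq:harnack} to these graphs, and to their differences, in the chart $\psi_{\zeta_i}$. Since $c_i$ oscillates by $O(\theta^{1/2})$ on $W'$, we obtain
\[d_i^{-2}h_\zeta(d_i\hat x,\xi)=\eta+o(1)\]
for bounded $\hat x$ and $\xi\in W'$, where $\eta$ is a real constant with $|\eta|\asymp1$. For real $\xi\in W'$ the heights $h_\zeta(0,\xi)$ form a Cantor set of diameter $\asymp\theta d_i^2$. Its thickness is at least $\tau^s(1-o(1))$, because it is a holonomy image of the small set $\mathcal K$.

At $(0,\eta,0)$ we have $\partial_{\hat x}Q=0$, while $\partial^2_{\hat x}Q$, $\partial_{\hat y}Q$ and $\partial_{\hat t}Q$ have modulus $\asymp1$. The $o(1)$ term in Proposition~\ref{prop:model} is holomorphic, so its derivatives in the rescaled variables are $o(1)$ too. Hence, for $|\hat t|$ smaller than a fixed constant, the function $x\mapsto X(x,h_\zeta(x,\xi),\xi)$ has a unique critical point near $\hat x=0$. It is nondegenerate and satisfies $\hat x=o(1)$. Its critical value is
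\[Z_\zeta=s+\theta\big(Q(0,\eta,\hat t)+o(1)\big).\]
Cauchy's estimate in the variables $\hat t$, $s/\theta^{1/2}$, $v/\beta$ gives (i).

For (ii), interpolate linearly between $h_\zeta$ and $h_{\zeta'}$. The derivative of the critical value along the interpolation is $\partial_yX\cdot(h_{\zeta'}-h_\zeta)$, evaluated at the real critical point. Since the unstable foliation is $C^1$, the second factor equals $(1+o(1))(h_{\zeta'}-h_\zeta)(0,\xi)$. Therefore
\[Z_{\zeta'}-Z_\zeta=\big(\partial_{\hat y}Q(0,\eta,0)+o(1)\big)\,\theta d_i^{-2}\,(h_{\zeta'}-h_\zeta)(0,\xi),\]
uniformly in $\zeta,\zeta'$. This proves (ii).

For (iii), center $\phi$ at the critical point on the leaf of $\zeta$, and first take $\kappa=\kappa_i$. The point with coordinates $(d_i\hat x',d_i^2\hat y')$ in $\phi$ has
\[\hat x=g_1\hat x'+o(1),\qquad\hat y=\eta+g_2\hat y'+o(1),\]
with real constants $|g_l|\asymp1$; here we use $r_0=o(d_i)$. The derivative of $X$ in $\hat x'$ vanishes exactly at the origin. For $|\hat x'|^2,|\hat y'|,|\hat t|\le\theta^{1/2}$, Taylor's formula thus gives
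\[X=Z_\zeta+\theta\big(b_5\hat x'^2U+b_6\hat y'V\big),\qquad U,V=1+o(1),\]
with real constants $|b_5|,|b_6|\asymp1$. Multiplying $\kappa$ by $b_6/b_5$ gives the required fold. Its height is at most that of $G$.
\end{proof}

\section{Contracting domains in three-parameter families}\label{sec:theorem}

We now show that every chain produced by our procedure can be made longer on a smaller window, and we pass to the limit.

\begin{theorem}\label{thm:general}
Assume {\rm(H1)--(H3)}. There are real parameters $\xi$ arbitrarily close to $\xi^0$ for which there exist a connected open set $B\subset\C^2$ meeting $\R^2$ and times $n_m\to\infty$ such that:
\begin{itemize}
\item[(i)] the sets $f_\xi^{n_m}(B)$ are uniformly bounded and their diameters tend to zero;
\item[(ii)] the orbit of every point of $B$ has an accumulation point in $\Lambda$.
\end{itemize}
\end{theorem}

\begin{proof}
Step 1 constructs a chain of length one. Steps 2 and 3 pass from length $j$ to length $j+1$. Step 4 produces $B$. Throughout, $L$ is large.

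\medskip
\textit{Step 1.} We build the first chain from the three tangencies. Let $\theta=\theta_1$. Replace the tangency points by backward iterates $q_l=\psi_p(x_l,0)$, $l=0,1,2$, with $|x_l|$ much smaller than $R$. A fixed iterate of $f$ sends $q_l$ to the stable axis of $\psi_p$, at $|y|<\delta/2$. Along the unstable axis, its first coordinate has a nondegenerate critical point $x_l(\xi)$ with critical value $g_l(\xi)$. The derivative of this coordinate in $y$ is nonzero there, since $f$ is a diffeomorphism. By (H3), $(g_0,g_1,g_2)$ are coordinates near $\xi^0$.

Compose with Lemma~\ref{lem:passage} at $p$, with $|\sigma|\asymp\theta^{-4}$. Put $x-x_l(\xi)=\theta^2\hat x$, $y=\theta^4\hat y$ and $g_l=\theta^4\hat g_l$. On a fixed polydisc in these variables, the first coordinate becomes
\[\Phi_l(\hat g_l+\mathrm{const}\cdot\hat x^2+\mathrm{const}\cdot\hat y)+o(1),\]
where the constants are nonzero, $\Phi_l$ is bounded and holomorphic, and $|\Phi_l'(0)|\asymp1$. Its critical value $v_l$ along $\hat y=0$ vanishes when $g_l=0$. Center the frame $\phi_l$, based at $p$, at the critical point, and restrict to $|\hat x|^2,|\hat y|,|\hat g_0|,|\hat g_1|,|\hat g_2|\le\theta$. As in Proposition~\ref{prop:leaves}(iii), we get three folds with $|\kappa_l|\asymp1$, width $\asymp\theta^4$, radius $\theta^2$, error zero, height $O(\theta^{4A})$, and $U,V=1+o(1)$. Their offsets $v_l=(\mathrm{const}+o(1))\hat g_l$ are coordinates on a parameter set of diameter $O(\theta^5)$, and range over discs of radius $\asymp\theta$.

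Compose the first fold with the map of Proposition~\ref{prop:transition}(ii), for $k=\zeta=p$ and $r=\omega_1\theta^{-5}$, and read the result in $\phi_1$. This is $F_1$. Compose the second with the map of Proposition~\ref{prop:transition}(i), for $r=\omega_2\theta^{-8}$. This is $G$. The third fold is $H$. It satisfies \eqref{eq:wH} because $\mu_0>20\eps a_1$.

Let $u$ be the coordinate of the base of the first transition map. It oscillates by $O(\theta^5)$, so $(v_0-u,v_1,v_2)$ are again coordinates. After rescaling the first two by the expansions, the map from these coordinates to $(t_1,s,v)$ is, up to $o(1)$, a product of univalent maps, by \eqref{eq:Tder}. This gives $W_1$. Condition (d) is empty.

\medskip
\textit{Step 2.} Given a chain of length $j$, we complete one more link and select a new fold. We use the notation of Section~\ref{sec:replay}.

By Lemma~\ref{lem:copies}, there is a Cantor set $K\subset\Lambda\cap W^u_\loc(z)$ of thickness larger than $\tau^u$, of diameter $\asymp\theta^{3/4}$, and within $O(\theta^{3/4})$ of $z$. Let $K(\xi)=\{u_k(\xi):k\in K\}$ be its set of coordinates in $\psi_z$. Since $\diam W_j\le\theta^3$, the coordinate $u_k$ of any point of $\Lambda\cap W^u_\loc(z)$ oscillates by $O(\theta^3)$ on $W_j$. Hence
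\begin{equation}\label{eq:u}
|\partial_{t_j}u_k|+|\partial_su_k|+|\partial_vu_k|\lesssim\theta
\end{equation}
on the part of $W_j$ where all three radii are halved.

On the real segment $\{t_j=v=0\}$ of $W''$, let $J(s)$ be the midpoint of the convex hull of $C(\xi)$. By Proposition~\ref{prop:leaves}, $J(s)=s+O(\theta)$ and $J'=1+o(1)$. The sets $K(\xi_j)$ and $J(K(\xi_j))$ have thickness larger than one, and their convex hulls nearly coincide. By the gap lemma there are $k,k'\in K$ with
\begin{equation}\label{eq:mid}
J(u_k(\xi_j))=u_{k'}(\xi_j).
\end{equation}

Apply Proposition~\ref{prop:transition}(ii) with this $k$, with $\zeta=\zeta_{j+1}$, and with $\theta^3$ in the role of $r$. We get a transition map, with horizontal part $T$, expansion $S\asymp\theta^{-4}$, and base coordinate $u=u_k+O(\theta^3)$. Its composition with $G$, read in $\phi_{j+1}$, will be $F_{j+1}$. It has width $\asymp\omega_{j+1}$ and offset
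\[t_{j+1}=T(s,\xi)-c_{j+1}(\xi).\]

Next apply Proposition~\ref{prop:transition}(i) at $z'$, with $r=\omega_{j+2}\theta_{j+1}^{-4}/w_H$. We get a transition map with horizontal part $T^+$ and expansion $S^+\asymp1/r$. Its composition with $H$ will be the new fold $G^+$. It has width $\asymp\omega_{j+2}\theta_{j+1}^{-4}$ and offset $s^+=T^+(v,\xi)$. By \eqref{eq:wH} and $\theta_{j+1}>\theta^2$,
\begin{equation}\label{eq:r}
r\le\theta^7\rho_j^{1/2}\rho_{j+1}^{1/4},\qquad\text{and hence}\qquad d_jr/\beta\le\theta^2\rho_j .
\end{equation}

Put $\tilde s=s-u(\xi)$. By \eqref{eq:u} we may use $(t_j,\tilde s,v)$ as coordinates. The polydisc
\[\Pi=\{|t_j|<\theta^{1/2}d_j,\ \ S|\tilde s|<\delta/6,\ \ S^+|v|<\delta/6\}\]
lies in $W''$, by \eqref{eq:r}. On $\Pi$, up to $o(1)$, the function $t_{j+1}$ depends only on $S\tilde s$, and $s^+$ depends only on $S^+v$. By \eqref{eq:Tder} and $|c_{j+1}|<R$, there is a real point $\xi_{j+1}\in\Pi$ at which
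\[t_j=v=0,\qquad t_{j+1}=s^+=0 .\]

At this point $s=u_k(\xi_j)+O(\theta^3)$. By \eqref{eq:mid}, the midpoint of the convex hull of $C(\xi_{j+1})$ is within $O(\theta^3)$ of $u_{k'}(\xi_{j+1})$. This hull has length $\asymp\theta^2$. So it contains a point of $K(\xi_{j+1})$, and it is much shorter than the hull of $K(\xi_{j+1})$. Neither Cantor set lies in a gap of the other. Since $\tau^s\tau^u>1$, the gap lemma gives $\zeta\in\mathcal K$ and $k''\in K$ with
\begin{equation}\label{eq:tangency}
Z_\zeta(\xi_{j+1})=u_{k''}(\xi_{j+1}).
\end{equation}

Let $\phi_{j+2}$ be the frame of Proposition~\ref{prop:leaves}(iii) for this $\zeta$. The new fold $H^+$ is the replay map read from $\phi_{j+2}$ to $\psi_{k''}$. By \eqref{eq:change}, its offset is
\[v^+=(g_0+o(1))(Z_\zeta-u_{k''}),\]
with a real constant $|g_0|\asymp1$.

\medskip
\textit{Step 3.} We check that these objects form a chain of length $j+1$.

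\emph{The window.} By Proposition~\ref{prop:leaves}(i), \eqref{eq:u} and \eqref{eq:tangency}, on $\Pi$ we have
\begin{equation}\label{eq:key}
Z_\zeta-u_{k''}=(b_4+o(1))\frac{\theta\,t_j}{d_j}+O\big(|\tilde s-\tilde s(\xi_{j+1})|\big)+O\Big(\frac{\theta|v|}{\beta}\Big).
\end{equation}
The last two terms are $O(\theta^3)$, by \eqref{eq:r}. Consequently the map
\[\big(S\tilde s,\ S^+v,\ t_j/(\theta^{1/2}d_j)\big)\longmapsto\big(t_{j+1},\ s^+,\ \theta^{-3/2}v^+\big)\]
is $o(1)$-close to a product of three maps of one variable. The first two satisfy \eqref{eq:Tder}, and the third is linear with slope of modulus $\asymp1$. On the polydisc with half the radii of $\Pi$ it is therefore injective, and its image contains $\D(R)^2\times\D(\nu)$ for a constant $\nu>0$. Let $W_{j+1}$ be the part of this polydisc where
\[(t_{j+1},s^+,v^+)\in\D(R)^2\times\D(\theta_{j+1}^2).\]
Its center is $\xi_{j+1}$ and its closure lies in $W'$. In each coordinate of $W_j$, the set $\Pi$ has relative size $O(\theta^4)$. By Cauchy's estimate, $\diam W_{j+1}\lesssim\theta^4\diam W_j\le\theta^7=o(\theta_{j+1}^3)$. This proves (a).

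\emph{The frames.} Since $|\kappa_{j+2}|\asymp|\kappa_i|$, the bound in (b) holds. The base and the center of $\phi_{j+2}$ are within $O(\theta_i^{100})$ of those of $\phi_i$. Going back from a frame to the one from which it was made, we pass through decreasing indices and end at $\phi_0$, $\phi_1$ or $\phi_2$. As $\sum_i\theta_i^{100}=o(1)$, all bases are within $o(1)$ of $p$, and all centers are within $o(1)$ of some $q_l$. So every $|c_m|$ stays much smaller than $R$, as assumed in Proposition~\ref{prop:leaves}.

\emph{The folds.} Lemma~\ref{lem:compose} applies to $F_{j+1}$ and $G^+$ over $W_{j+1}$. Their heights are $O(\theta_{j+1}^{-1}\rho_j^{100})$, which is less than $\rho_{j+2}^{20}$. The height and the error of $H^+$ are $O(\rho_{j+1}^{20})=o(\rho_{j+3}^5)$. Its width is $\asymp d_i^2/\theta$. This is $o(1)$, because $d_i^2\le\rho_{i+1}^{1/37}$ and $a_j\le30a_{i+1}$. By Lemma~\ref{lem:numbers},
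\[d_i^2\ge e^{-L(2a_i-2^{i-j}a_{j+1})}\ge e^{-L\mu_j}\theta_{j+1}^{-16}=\omega_{j+3}\,\rho_{j+1}^{-1/2}\rho_{j+2}^{-1/4}\,\theta_{j+1}^{-16}.\]
This gives \eqref{eq:wH} for $j+1$, and proves (c).

\emph{The offsets.} The function $t_{j+1}$ is bounded and holomorphic for $S|\tilde s|<\delta/6$, $|t_j|<R/2$, $|v|<\theta^2/2$. So on $\Pi$ its derivatives in $t_j$ and $v$ are $O(\theta^{-2})$, while its derivative in $\tilde s$ is within $S/5$ of $\pm S$. Hence
\[|\tilde s-\tilde s(\xi_{j+1})|\lesssim|t_{j+1}|+|t_j|+|v| .\]
Insert this in \eqref{eq:key}. Since $d_j/\theta=o(1)$ and $\beta<\theta$, we obtain
\[|t_j|\lesssim\frac{d_j}{\theta}\big(|t_{j+1}|+|v^+|\big)+\frac{d_jr}{\beta}.\]
Now $d_j/\theta=\theta^{-5/2}\omega_{j+1}^{1/2}$, and $d_jr/\beta\le\theta^2\rho_j$. This gives \eqref{eq:last} for $j+1$. If $j\ge2$, then on $W_{j+1}$ we have $|v|\lesssim r$, and \eqref{eq:r} gives $\theta_{j-1}^{-3}\omega_j^{1/2}|v|\le\theta_{j-1}\rho_{j-1}$. So \eqref{eq:last} for $j$ turns into \eqref{eq:old} with $m=j$. This proves (d).

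\medskip
\textit{Step 4.} We pass to the limit. The windows are nested, their diameters tend to zero, and their centers are real. They intersect in one real parameter $\xi$, which tends to $\xi^0$ as $L\to\infty$.

This parameter belongs to the set $W'$ of every chain. Fix $m\ge1$ and let $j\to\infty$ in Lemma~\ref{lem:offsets}. Since $2^{-j}a_{j+1}\to0$, we have $d_m\to\rho_m$. Hence
\[|t_m(\xi)|\le3\theta_m\rho_m .\]
For a small constant $\nu>0$ let
\[B_m=\{|x|<\nu\rho_m,\ |y|<\nu^2\rho_m^2\}.\]
The box $B_{m-1}$ lies in the domain of $F_m$. On it, the first coordinate of $F_m$ has modulus at most
\[3\theta_m\rho_m+C\,\frac{\nu^2\rho_{m-1}^2+\rho_m^5}{\omega_m}=(C\nu^2+o(1))\,\rho_m,\]
and the second has modulus at most $\rho_m^5$. With $\nu<1/(2C)$ we get $F_m(B_{m-1})\subset B_m$ for all $m$. Thus $B=\phi_0(B_0)$ satisfies (i).

Finally, between $\phi_j(B_j)$ and $\phi_{j+1}(B_{j+1})$ an orbit enters the transition map of Step 2 within $O(\theta_j^4)$ of its base, which is a point of $\Lambda$. This proves (ii).
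\end{proof}

\section*{Appendix}

Here we apply Theorem~\ref{thm:general} to the family \eqref{eq:henon}, and so prove Theorem~\ref{thm:main}.

\subsubsection*{The cubic H\'enon family}
Write $\xi=(\alpha,\gamma,b)$ and $P_\xi(x)=x^3-3x+\alpha x+\gamma$. In (1)--(3), $\xi$ ranges over a small complex neighborhood of $0$, and the degenerate value $b=0$ is allowed. Let $p$ be the fixed point near the origin. Its multipliers are $\sigma\approx-3$ and $b/\sigma$.

(1) The unstable manifold of $p$ has an entire parametrization $\Psi_\xi$, holomorphic in $\xi$, with $f\circ\Psi_\xi(u)=\Psi_\xi(\sigma u)$. At $\xi=0$ we can take
\[\Psi_0(u)=\big(2\sin u,\ -2\sin(u/3)\big).\]
Near $u=-\pi/6$, $7\pi/6$ and $\pi/6$ we obtain three arcs $y=h_l(x,\xi)$, $l=1,2,3$, of $W^u(p)$. The first two lie over the critical point $x=-1$ of $P_0$, and $h_1(-1,0)\ne h_2(-1,0)$. The third lies over $x=1$.

(2) Pulling back $W^s_\loc(p)$ once gives a graph $x=g_0(y,\xi)$ in $W^s(p)$ over $|y|<3$, with $|g_0|<1/2$. The preimage of a graph $x=g(y,\xi)$ has the equation $P_\xi(x)-by=g(x,\xi)$. On the circle $|x-2|=1/2$,
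\[|P_0(x)-2|=|x-2|\,|x+1|^2\ge25/8>3 .\]
If $|g-2|<3$, Rouch\'e's theorem therefore gives a unique solution with $|x-2|<1/2$. By induction we obtain graphs $x=g_n^+(y,\xi)$ in $W^s(p)$, $n\ge1$, with $|g_n^+-2|<1/2$, on a fixed neighborhood of $\xi=0$. In the same way we obtain graphs $g_n^-$ near $x=-2$. By Montel's theorem, $g_n^\pm\to g^\pm$ along a subsequence.

For $b=0$ the function $g_n^\pm$ does not depend on $y$. It is a point that reaches the fixed point of $P_\xi$ near $0$ in exactly $n$ steps. These points are distinct for distinct $n$, and they converge to the fixed point of $P_\xi$ near $\pm2$.

(3) For $h=h_l$ and a graph $g$ as above, let $\Gamma(h,g)(\xi)$ be the critical value of
\[x\longmapsto P_\xi(x)-b\,h(x,\xi)-g(x,\xi)\]
at its nondegenerate critical point near $\mp1$. For $b\neq0$ this is the splitting function of a quadratic tangency between the image of the arc $h$ and the graph $g$.

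Let $\Gamma_1=\Gamma(h_1,g^+)$, $\Gamma_2=\Gamma(h_2,g^+)$ and $\Gamma_3=\Gamma(h_3,g^-)$. They vanish at $\xi=0$. Since $P_0'(\pm2)=9$, on the plane $b=0$ we have, to first order,
\[\Gamma_1=\Gamma_2=\frac{9\gamma-6\alpha}{8},\qquad\Gamma_3=\frac{9\gamma+6\alpha}{8}.\]
Moreover $\partial_b(\Gamma_1-\Gamma_2)(0)=h_2(-1,0)-h_1(-1,0)\ne0$. So the $\Gamma_l$ are local coordinates at $0$.

For large $n\ne n'$ in the subsequence, the functions
\[\Gamma(h_1,g_n^+),\qquad\Gamma(h_2,g_{n'}^+),\qquad\Gamma(h_3,g_n^-)\]
therefore have a common real zero, as close to $0$ as we wish, at which they are local coordinates. At this zero $b\ne0$, because on $b=0$ the first two functions differ by $g_{n'}^+-g_n^+\ne0$.

(4) Apply Theorem~\ref{thm:newhouse} to the first tangency, along the real curve on which the other two persist. We obtain a nearby parameter $\xi^0$ at which $p$ lies in a horseshoe $\Lambda$ satisfying (H2), and has a quadratic tangency that unfolds generically along the curve. Together with the two persistent tangencies, this gives (H3).

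If $(x_n,x_{n-1})_{n\in\mathbb Z}$ is a bounded orbit, the relation $x_{n+1}=P_\xi(x_n)-bx_{n-1}$ forces $\sup|x_n|\le3$. Hence $\|Df\|\le40$ on $\Lambda$, and (H1) holds once $|b|<40^{-A}$.

(5) Let $\xi$ and $B$ be given by Theorem~\ref{thm:general}. A forward orbit of a H\'enon map is either bounded or tends to infinity. So $B\subset K^+$, and $B$ lies in a Fatou component $\Omega\subset K^+$ that meets $\R^2$.

Suppose that $f^k(\Omega)=\Omega$ for some $k\ge1$. Since $|b|<1/9$, Theorem~\ref{thm:LP} applies to $f^k$. The $\omega$-limit set under $f^k$ of a point of $B$ then lies in the Fatou set or is a semi-parabolic point. In both cases it misses $\Lambda$, since the derivatives of the iterates are unbounded at each point of $\Lambda$, and the periodic points of $\Lambda$ are saddles. As $\Lambda$ is invariant, this contradicts Theorem~\ref{thm:general}(ii). Therefore $\Omega$ is wandering, and Theorem~\ref{thm:main} is proved. \qed

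\begin{thebibliography}{99}

\bibitem{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters, and J. Raissy. A two-dimensional polynomial mapping with a wandering Fatou component. \emph{Ann. of Math. (2)}, 184:263--313, 2016.

\bibitem{BS1} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity. \emph{Invent. Math.}, 103:69--99, 1991.

\bibitem{BS2} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence. \emph{J. Amer. Math. Soc.}, 4:657--679, 1991.

\bibitem{Be} P. Berger. Emergence in dynamical systems. arXiv:2609.28264, 2026.

\bibitem{BB} P. Berger and S. Biebler. Emergence of wandering stable components. \emph{J. Amer. Math. Soc.}, 36:397--482, 2023. Numbering as in arXiv:2001.08649.

\bibitem{CV} E. Colli and E. Vargas. Non-trivial wandering domains and homoclinic bifurcations. \emph{Ergodic Theory Dynam. Systems}, 21:1657--1681, 2001.

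\bibitem{KS} S. Kiriki and T. Soma. Takens' last problem and existence of non-trivial wandering domains. \emph{Adv. Math.}, 306:524--588, 2017.

\bibitem{LP} M. Lyubich and H. Peters. Classification of invariant Fatou components for dissipative H\'enon maps. \emph{Geom. Funct. Anal.}, 24:887--915, 2014.

\bibitem{Ne} S. Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES}, 50:101--151, 1979.

\bibitem{PT} J. Palis and F. Takens. \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}. Cambridge University Press, 1993.

\bibitem{PY} J. Palis and J.-C. Yoccoz. Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles. \emph{Publ. Math. IH\'ES}, 110:1--217, 2009.

\bibitem{Ro} C. Robinson. Bifurcation to infinitely many sinks. \emph{Comm. Math. Phys.}, 90:433--459, 1983.

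\bibitem{Su} D. Sullivan. Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains. \emph{Ann. of Math. (2)}, 122:401--418, 1985.

\end{thebibliography}
\end{document}
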